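\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newcommand\sK{{\mathcal K}}
\newcommand\sO{{\mathcal O}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bC{{\mathbb C}}
\newcommand\HR{H^{1,1}_{\bR}}
\DeclareMathOperator{\Int}{Int}
\newcommand\proof{\noindent{\bf Proof.\ }}
\newcommand\qed{\hspace*{\fill}Q.E.D.\par\medskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{notations}[theorem]{Notations}

\begin{document}
\title{Projectivity from the dual K\"ahler cone,\\ without classification}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

By Kodaira's embedding theorem, one rational point in the K\"ahler cone
$\sK(X)$ makes a compact K\"ahler manifold $X$ projective. Oguiso and
Peternell asked what a rational point in the interior of the dual cone
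$\sK^*(X)$ implies for the algebraic dimension $a(X)$. A surface with such
a point is projective [Hu99], [OP00]. In dimension three, the main result
of [OP04], Theorem (0.2) there, is the following.

\begin{theorem}[Oguiso--Peternell]\label{OP}
Suppose that the interior of the dual K\"ahler cone of a smooth compact
K\"ahler threefold $X$ contains the class of an effective curve. Then
either $a(X)\geq 2$, or $X$ is simple and not Kummer.
\end{theorem}

Their proof runs through Fujiki's classification [Fu83] of threefolds with
$a(X)\leq 1$. It needs the surface case and a study of interior points
under blow-ups. The closest later work is due to Lin [Li24, Theorem 1.8],
who replaces the curve by an arbitrary rational class. He also uses
Fujiki's classification, and then treats tori and two kinds of torus
fibrations separately. Both papers leave open whether $a(X)=2$ can occur.

We give a short argument which needs no classification and does not depend
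on the dimension. It proves more.

\begin{theorem}\label{main}
Let $X$ be a compact K\"ahler manifold of dimension $n$. If
$\Int\sK^*(X)$ contains a class $\gamma\in H^{2n-2}(X,\bQ)$, then $X$ is
projective.
\end{theorem}

The class of a curve is rational, so (\ref{OP}) follows, with $a(X)=3$ and
with no exceptional case.

The idea is to minimize a sum of negative powers of volumes of
subvarieties over the K\"ahler classes $x$ with $\gamma\cdot x=1$. By the
Hodge index theorem, the minimum is a non-degenerate critical point on the
whole hyperplane $\gamma\cdot x=1$ of $H^2(X,\bC)$. Non-degenerate
critical points are isolated, which forces them to be of type $(1,1)$, and
their span is defined over $\bQ$. So Kodaira's theorem applies. Besides
these classical results and desingularisation, we use only the
Demailly--P\u aun description of the K\"ahler cone. That description says
nothing about rational classes, and it is already an input of
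[OP04, (1.8)].

Several ingredients have precedents. Huybrechts used the Demailly--P\u aun
theorem to prove projectivity of hyperk\"ahler manifolds in the erratum to
[Hu99]. Lehmann and Xiao [LX16] optimize the volume of $X$ over nef
classes of given degree on a curve class. Their optimum may lie on the
boundary of the cone. We keep ours inside by adding terms for
subvarieties, which is the barrier method of nonlinear programming [FM68].
The use of the $\bC^*$-action and of the linear span in sect.~3 is a
variant of a lemma of Deligne, see [Vo04, sect.~3.1].

The proof of (\ref{main}) is complete at the end of sect.~3. Sect.~4 is a
supplement. There we deduce the following statement, which contains the
other theorem of the introduction of [OP04], numbered (0.5).

\begin{corollary}\label{normal}
A compact K\"ahler manifold which contains a smooth compact curve with
ample normal bundle is projective.
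\end{corollary}

\tableofcontents

\section{Preliminaries}

We fix notation and state the results to be quoted. Throughout, $X$ is a
connected compact K\"ahler manifold of dimension $n\geq 1$. A
{\it subvariety} is an irreducible closed analytic subset of positive
dimension, possibly $X$ itself.

\begin{notations}\rm
(1) We write $H^2(X,\bR)=\HR\oplus T$, where $\HR$ and $T$ consist of the
real classes in $H^{1,1}(X)$ and in $H^{2,0}(X)\oplus H^{0,2}(X)$
respectively.\\
(2) $\sK(X)\subset\HR$ is the open convex cone of K\"ahler classes.
$\sK^*(X)$ is the cone of real classes in $H^{n-1,n-1}(X)$ which are
non-negative on $\sK(X)$. Its interior is taken in the space of real
$(n-1,n-1)$-classes.\\
(3) For a subvariety $Y$ of dimension $d$ we put
$$ v_Y(x)=\int_Y x^d,\qquad x\in H^2(X,\bC). $$
This is a polynomial with rational coefficients with respect to any basis
of $H^2(X,\bQ)$. It is positive on $\sK(X)$, hence non-negative on
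$\overline{\sK(X)}$.
\end{notations}

\begin{theorem}[Demailly--P\u aun]\label{DP}
For every $\beta\in\overline{\sK(X)}\setminus\sK(X)$ there is a subvariety
$Y$ with $v_Y(\beta)=0$.
\end{theorem}

Indeed, [DP04, Theorem 0.1] says that $\sK(X)$ is a connected component of
the set $\{x\in\HR : v_Y(x)>0 \mbox{ for all } Y\}$. In particular it is
closed in this set.

The next statement is the degree two case of the Hodge--Riemann relations
[Vo02, sect.~6.3.2].

\begin{theorem}[Hodge index theorem]\label{HI}
Let $n\geq 2$, let $\alpha\in\sK(X)$, and let $w\neq 0$ be a real class of
degree two with $\int_X\alpha^{n-1}w=0$. Then $\int_X\alpha^{n-2}w^2$ is
negative if $w\in\HR$, and positive if $w\in T$.
\end{theorem}

We also use Kodaira's theorem [Ko54] that $X$ is projective if $\sK(X)$
meets $H^2(X,\bQ)$. Finally, every subvariety of $X$ has a
desingularisation which is a compact K\"ahler manifold. This follows from
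Hironaka's embedded resolution (see [BM97]), since blowing up a
submanifold of a compact K\"ahler manifold preserves the K\"ahler
property.

\section{Volume functions and critical points}

In this section we construct the critical point. First we express the
Hodge index theorem in terms of Hessians.

\begin{proposition}\label{hess}
Let $Y$ be a subvariety, $m$ a positive integer and $\alpha\in\sK(X)$.
Consider the function $v_Y^{-m}$ near $\alpha$ in $H^2(X,\bR)$.\\
(1) Its differential at $\alpha$ vanishes on $T$.\\
(2) Its Hessian at $\alpha$ is positive semi-definite on $\HR$ and
negative semi-definite on $T$. If $Y=X$, both restrictions are definite.
\end{proposition}

\proof (1) For $u\in T$ and $d=\dim Y$, the class $\alpha^{d-1}u$ has no
$(d,d)$-component. So $\int_Y\alpha^{d-1}u=0$.

(2) Suppose first that $Y=X$. Write a given non-zero $u\in H^2(X,\bR)$ as
$u=s\alpha+w$ with $s\in\bR$ and $\int_X\alpha^{n-1}w=0$. Then
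$$ \frac{v_X(\alpha+tu)}{v_X(\alpha)}=(1+st)^n+qt^2+O(t^3),\qquad
   q=\binom n2\,\frac{\int_X\alpha^{n-2}w^2}{v_X(\alpha)}. $$
(If $n=1$, then $w=0$ and $T=0$, and we put $q=0$.) Hence
$$ \frac{d^2}{dt^2}\Big|_{t=0}v_X(\alpha+tu)^{-m}
   =v_X(\alpha)^{-m}\bigl(mn(mn+1)s^2-2mq\bigr). \eqno(*) $$
If $u\in\HR$, then either $w\neq0$ and $q<0$ by (\ref{HI}), or $w=0$ and
$s\neq0$. So $(*)$ is positive. If $u\in T$, then $s=0$, and $q>0$ by
(\ref{HI}). So $(*)$ is negative.

For general $Y$, take a K\"ahler desingularisation
$\mu:\hat Y\to Y\subset X$. Then $v_Y=v_{\hat Y}\circ\mu^*$, and the
linear map $\mu^*$ respects types. The function $v_{\hat Y}^{-m}$ is
smooth near $\mu^*\alpha$, because
$v_{\hat Y}(\mu^*\alpha)=v_Y(\alpha)>0$. Let $\eta\in\sK(\hat Y)$. Apply
the first case to $\hat Y$ and the K\"ahler class
$\mu^*\alpha+\epsilon\eta$, and let $\epsilon>0$ tend to $0$. \qed

Now fix a rational class $\gamma\in\Int\sK^*(X)$ and consider the affine
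hyperplane
$$ A=\{x\in H^2(X,\bC) : \gamma\cdot x=1\}. $$
As usual, a critical point is called {\it non-degenerate} if the Hessian
there is a non-degenerate bilinear form.

\begin{proposition}\label{crit}
There are subvarieties $Y_1,\dots,Y_r$ and positive integers
$c_1,\dots,c_r,m$ such that the rational function
$$ \Phi=\sum_{j=1}^r (c_jv_{Y_j})^{-m} $$
on $A$ has a non-degenerate critical point $\alpha$ which is a K\"ahler
class.
\end{proposition}

\proof (1) {\it Choice of $\Phi$ and $\alpha$.} Being an interior point,
$\gamma$ is positive on $\overline{\sK(X)}\setminus\{0\}$. So it has a
positive lower bound on the unit vectors of $\overline{\sK(X)}$, for any
norm. Therefore
$$ S=A\cap\overline{\sK(X)} $$
is compact and contains a K\"ahler class $\omega$. For each subvariety $Y$
choose a positive integer $c_Y$ with $c_Yv_Y(\omega)\geq2$. By (\ref{DP}),
the open sets $\{c_Yv_Y<1\}$ of $\HR$ cover the compact set
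$S\setminus\sK(X)$. Choose $Y_1=X,Y_2,\dots,Y_r$ giving a finite subcover,
put $c_j=c_{Y_j}$, and choose $m$ with $2^m>r$.

Then $\Phi$ defines a continuous map $S\to(0,+\infty]$, and
$$ \Phi(\omega)\leq r2^{-m}<1,\qquad
   \Phi>1 \mbox{ on } S\setminus\sK(X). $$
So the minimum of $\Phi$ on $S$ is attained at a K\"ahler class $\alpha$.

(2) {\it $\alpha$ is critical.} Since $\gamma$ has type $(n-1,n-1)$, it
vanishes on $T$. Hence the tangent space of $A$ is the complexification of
$U\oplus T$, where
$$ U=\{u\in\HR : \gamma\cdot u=0\}. $$
The differential of $\Phi$ at $\alpha$ vanishes on $U$ by minimality, as
$\sK(X)$ is open in $\HR$. It vanishes on $T$ by (\ref{hess})(1).

(3) {\it $\alpha$ is non-degenerate.} Since $Y_1=X$, the Hessian $h$ of
$\Phi$ at $\alpha$ is positive definite on $U$ and negative definite on
$T$, by (\ref{hess})(2). For $u\in U$ and $w\in T$, not both zero, we get
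$$ h(u+w,u-w)=h(u,u)-h(w,w)>0. $$
So $h$ is non-degenerate on $U\oplus T$. The complex Hessian of $\Phi$ on
$A$ is the $\bC$-bilinear extension of $h$, and is therefore
non-degenerate too. \qed

\section{Critical points and projectivity}

We keep $\Phi$ and $\alpha$ from (\ref{crit}), and now look at all complex
critical points together. Let $Z$ be the set of non-degenerate critical
points of $\Phi$ in the open subset of $A$ where no $v_{Y_j}$ vanishes.
Let $W\subset H^2(X,\bC)$ be the complex linear span of $Z$.

\begin{proposition}\label{span}
(1) $W\subset H^{1,1}(X)$.\\
(2) $W$ has a basis consisting of rational classes.
\end{proposition}

\proof (1) Let $\lambda\in\bC^*$ act on $H^{p,q}(X)$ as multiplication by
$\lambda^{p-q}$. This is an action by automorphisms of the cohomology
ring. It preserves $A$, because $\gamma\cdot x$ depends only on the
$(1,1)$-component of $x$. It preserves each $v_Y$, because $\int_Yx^d$
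depends only on the $(d,d)$-component of $x^d$. Hence it preserves $\Phi$
and $Z$.

By the inverse function theorem, applied to the gradient of $\Phi$, the
set $Z$ is discrete. As $\bC^*$ is connected, it fixes every point of $Z$.
The fixed classes in $H^2(X,\bC)$ are those of type $(1,1)$.

(2) Choose a basis of $H^2(X,\bQ)$ in which the first coordinate of $x$ is
$\gamma\cdot x$. On $A$, the function $\Phi$ is a rational function of the
remaining coordinates, with rational coefficients. So $Z$ is defined by
conditions $P=0$ and $P\neq0$ for certain polynomials $P$ over $\bQ$.
Thus every field automorphism of $\bC$, acting on coordinates, preserves
$Z$ and hence $W$.

The subspace $W$ has exactly one basis in reduced row echelon form. By
uniqueness, the entries of this basis are fixed by all automorphisms of
$\bC$. So they are rational. \qed

\noindent{\bf Proof of Theorem \ref{main}.} By (\ref{span}), the space
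$W\cap H^2(X,\bR)$ lies in $\HR$, and its rational points are dense in it.
It contains the K\"ahler class $\alpha$. Since $\sK(X)$ is open in $\HR$,
it also contains a rational K\"ahler class. By Kodaira's theorem, $X$ is
projective. \qed

\section{Curves with ample normal bundle}

Nothing in this section is needed for (\ref{OP}) or (\ref{main}). To
obtain (\ref{normal}) from (\ref{main}), we show that a curve with ample
normal bundle gives an interior point of $\sK^*(X)$. This is Conjecture
(0.3) of [OP04]. The corresponding statement for the Mori cone of a
projective manifold is due to Ottem [Ot16]; see also Fulger [Fl21]. We
carry over to currents the principle behind the projective case: the
degree of an effective divisor on the curve bounds its multiplicity at a
point of the curve.

We write $\nu(\Theta,x)$ for the Lelong number of a closed positive
$(1,1)$-current $\Theta$ at $x$. The current has {\it analytic
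singularities} if its local potentials are of the form
$c\log\sum_i|g_i|^2+O(1)$, with $c>0$ and finitely many holomorphic $g_i$.

\begin{theorem}[Demailly]\label{mass}
Let $\alpha\in\sK(X)$, $x\in X$ and $0<\tau<v_X(\alpha)^{1/n}$. Then
$\alpha$ contains a closed positive current $\Theta$ with analytic
singularities and $\nu(\Theta,x)\geq\tau$.
\end{theorem}

Without the condition on singularities, this is the mass concentration
theorem of [De93, sect.~6]; see [TW12] for the formulation with real
classes. To get analytic singularities, apply it to $(1-\epsilon)\alpha$
and $\tau+\epsilon$ with $\epsilon$ small. Then regularize by
[De92, Proposition 3.7], which loses arbitrarily little in positivity and
in Lelong numbers, and add a K\"ahler form of class $\epsilon\alpha$.

\begin{theorem}\label{ample}
Let $n\geq2$ and let $C\subset X$ be a smooth connected compact curve
whose normal bundle $N$ is ample. Then $[C]\in\Int\sK^*(X)$.
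\end{theorem}

\proof Let $\pi:\hat X\to X$ be the blow-up along $C$, and let
$E=\pi^{-1}(C)$, a projective manifold. Fix $x\in C$ and a point $y$ of
the fibre $F=\pi^{-1}(x)$. We also write $F$ for the class of this divisor
on $E$, and we put $\xi=c_1(\sO_E(-E))$.

(1) {\it $\xi$ is not pseudo-effective.} For small rational $\delta>0$,
the $\bQ$-twist $N\langle-\delta x\rangle$ and its symmetric powers are
ample [La04, sect.~6.2]. So every quotient line bundle of $S^kN$ has
degree greater than $k\delta$. Whenever $k$ and $k\delta$ are positive
integers, this gives
$$ H^0\bigl(E,\sO_E(-kE)\otimes\sO_E(k\delta F)\bigr)
   ={\rm Hom}\bigl(S^kN,\sO_C(k\delta x)\bigr)=0. $$
Thus $\xi+\delta F$ is not big. But it is a positive combination of $\xi$
and of $\xi+bF$, which is ample for $b\gg0$. This proves (1).

(2) Suppose that $[C]$ is not an interior point. Then $\beta\cdot C=0$ for
some non-zero $\beta\in\overline{\sK(X)}$. Let $\omega\in\sK(X)$. As
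$\beta$ contains a non-zero closed positive current, we have
$\int_X\omega^{n-1}\beta>0$. So the K\"ahler classes $\omega+k\beta$
satisfy
$$ v_X(\omega+k\beta)\geq nk\int_X\omega^{n-1}\beta\longrightarrow\infty
   \qquad (k\to\infty). $$
By (\ref{mass}) they contain closed positive currents $\Theta_k$ with
analytic singularities such that $\nu(\Theta_k,x)\to\infty$.

Dividing the functions $g_i\circ\pi$ by the highest common power of a
local equation of $E$, we obtain
$$ \pi^*\Theta_k=a_k[E]+R_k,\qquad a_k\geq0, $$
where $R_k$ is closed and positive, and its potentials are not identically
$-\infty$ on $E$. So $R_k|_E$ is a closed positive current. Its class is
$(\omega\cdot C)F+a_k\xi$. Since the pseudo-effective cone of $E$ is
closed, (1) shows that the $a_k$ are bounded. Hence the currents $R_k|_E$
have bounded mass, and therefore bounded Lelong numbers at $y$. Lelong
numbers do not decrease under pull-back or restriction, so
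$$ \nu(\Theta_k,x)\leq\nu(\pi^*\Theta_k,y)=a_k+\nu(R_k,y)
   \leq a_k+\nu(R_k|_E,y). $$
The right hand side is bounded, a contradiction. \qed

Corollary \ref{normal} follows from (\ref{ample}) and (\ref{main}) with
$\gamma=[C]$.

\end{document}
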